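# The Ravenel–May spectral sequence collapses exactly when $p\ge 2n-1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p>n+1$, Ravenel constructed a spectral sequence from the cohomology of an $n^2$-dimensional Lie algebra $L(n,n)$ to the cohomology of the Morava stabilizer algebra $S(n)$. We prove that it collapses if and only if $p\ge 2n-1$, and that the two cohomology rings are isomorphic if $p>3n-3$. The first nonzero differential occurs at $(n,p)=(5,7)$. It follows that Lazard's comparison of group and Lie algebra cohomology fails for saturated pro-$p$ groups, both modulo $p$ and integrally.

## 1. Introduction

Throughout, $n\ge1$ and **$p>n+1$ is prime**. Let
$$\mathcal O=W(\mathbb F_{p^n})\langle\Pi\rangle/(\Pi^n-p,\ \Pi w-\mathrm{Frob}(w)\Pi),\qquad \mathfrak P=\Pi\mathcal O,\qquad G=1+\mathfrak P .$$
Then $G$ is the strict Morava stabilizer group of height $n$. Each $g\in G$ is uniquely $1+\sum_{i\ge1}[t_i(g)]\Pi^i$, where brackets denote Teichmüller lifts. The functions $t_i$ generate the Morava stabilizer algebra
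$$S(n)=\mathbb F_p[t_1,t_2,\dots]/(t_i^{p^n}-t_i).$$
It is an $\mathbb F_p$-form of the Hopf algebra of continuous functions $G\to\mathbb F_{p^n}$, so $H^*S(n)\otimes\mathbb F_{p^n}=H^*(G,\mathbb F_{p^n})$. This ring is the starting point of height $n$ calculations in chromatic homotopy theory [R2, Ch. 6].

In 1977 Ravenel [R1] constructed the *Ravenel–May spectral sequence*
$$H^*(L(n,n),\mathbb F_p)\Longrightarrow H^*S(n).$$
The Lie algebra $L(n,n)$ is recalled in §2. We answer the following question, stated as Question 1.1 in [S1].

> For which $n$ and $p>n+1$ does this spectral sequence collapse?

### Previous results

* Ravenel [R1] asserted collapse for all $p>n+1$. He withdrew the argument in [R2, §6.3] and suggested a possible differential at $(n,p)=(9,11)$.
* Collapse holds for $n\le3$ by explicit calculation [R2, §6.3], [Ya]. Height four at large primes is studied in [S2].
* Salch [S1] proved collapse, and an isomorphism of rings, for $p$ larger than an unspecified function of $n$. He records that Ravenel's assertion was undecided for $n>3$, and that no nonzero differential was known for any $p>n+1$.
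* Dotto and Le Hung [DL] computed the summand $H^*(\mathcal O^\times,\mathbb F_{p^n})$ of $H^*(G,\mathbb F_{p^n})$ for all $p>n+1$. Kang and Salch [KS] had done so for large $p$.
* According to [DL], Ardakov has a degeneration theorem for saturated groups under a constraint on $p$. That work is listed there as in preparation, and I have not seen its hypothesis.

### New results

**Theorem A.** *Let $p>n+1$.*

1. *If $p\le 2n-3$, then $\dim H^sS(n)<\dim H^s(L(n,n),\mathbb F_p)$ for $s=p$ and $s=p+1$.*
2. *If $p\ge 2n-1$, these dimensions are equal for every $s$.*
3. *If $p>3n-3$, then $H^*S(n)\cong H^*(L(n,n),\mathbb F_p)$ as graded $\mathbb F_p$-algebras.*
4. *In all cases the dimensions are equal for $s<p$.*

The first page is finite-dimensional, so collapse is equivalent to equality of dimensions. Since $p$ is odd, (1) and (2) cover all cases.

**Corollary B.** *The Ravenel–May spectral sequence collapses if and only if $p\ge2n-1$. It collapses for every $p>n+1$ if and only if $n\in\{1,2,3,4,6\}$.*

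Lazard [La] compared group and Lie algebra cohomology with rational coefficients. Huber, Kings and Naumann [HKN] proved an integral version for saturated equi-$p$-valued groups. Garaialde Ocaña, González-Sánchez and Guerrero-Sánchez [GGG, §1] conjectured that $H^*(\Gamma,\mathbb F_p)\cong H^*(\log\Gamma,\mathbb F_p)$ for every saturable pro-$p$ group $\Gamma$. This conjecture is false.

**Corollary C.** *For each prime $p\ge7$ there is a saturated pro-$p$ group $\Gamma$ of finite rank with*
$$\dim H^p(\Gamma,\mathbb F_p)<\dim H^p(\log\Gamma,\mathbb F_p).$$
*For this group, $H^*(\Gamma,\mathbb Z_p)\not\cong H^*(\log\Gamma,\mathbb Z_p)$ as graded $\mathbb Z_p$-modules.*

Theorem D in §7 gives analogous results for pro-$p$ Iwahori subgroups of $\mathrm{GL}_n$.

### Method and credit

The guiding idea comes from the work of Kozioł and Pépin [KP] on derived Satake morphisms. They pass from a $p$-valued group to its Lie algebra by the Lazard–Sorensen spectral sequence [So]. They then split a cohomology complex by showing that, for $p$-small weights, a torus separates its pieces.

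We apply this separation argument to an abelian normal subgroup of an algebraic model $N$ of $G$. The relevant weights are small enough when $p\ge2n-1$. For smaller $p$ we exhibit a relation that holds on $G$ but not on the Lie algebra.

The model $N$, and its use to produce permanent cycles, are due to Salch [S1]. The semidirect decomposition in §5 is that of [DL]. Lemma 3.1 is a weight estimate in the style of Friedlander and Parshall [FP]. The universal classes in §5 follow Charlap and Vasquez [CV]. The obstruction in polynomial degree $p$ is of the kind studied by Petrov [Pe], who showed that it need not vanish in general.

## 2. The algebraic model

### 2.1. Definitions

Let $k$ be a field of characteristic $p$. All constructions involving only $N$ and $L$ below are defined over $\mathbb F_p$ and commute with field extension.

Let $J$ be the nonunital associative $k$-algebra with basis
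$$e_{a,b}\qquad(a,b\in\mathbb Z,\ \ a<b\le a+n),\qquad e_{a+n,b+n}=e_{a,b}.$$
We view $e_{a,b}$ as a path of *length* $b-a$ in an oriented $n$-cycle. The product is concatenation: $e_{a,c}e_{c,b}=e_{a,b}$ if $b-a\le n$. It is zero if the paths do not compose or their total length exceeds $n$.

Let $N=1+J$, a unipotent algebraic group with coordinates $x_{a,b}$. Its Lie algebra $L$ is $J$ with the commutator bracket. This is $L(n,n)\otimes k$: Ravenel's basis vector with indices $(i,j)$ is $e_{j,j+i}$. In terms of the dual basis $h_{a,b}$, the Chevalley–Eilenberg complex $\Lambda L^*$ has differential
$$dh_{a,b}=-\sum_{a<c<b}h_{a,c}h_{c,b}.$$

Let $Q=\bigoplus_{i\in\mathbb Z/n}\mathbb Z\alpha_i$, and let $Q^+$ be the set of elements with nonnegative coefficients. Give $x_{a,b}$ and $h_{a,b}$ the *weight* $\alpha_a+\dots+\alpha_{b-1}$. All its coefficients are $0$ or $1$. Give $e_{a,b}$ the opposite weight. The *length* of a weight is the sum of its coefficients.

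With these weights $k[N]$ is a $Q$-graded Hopf algebra. A *graded module* means a $Q$-graded rational module, and a subscript $\lambda$ denotes the part of weight $\lambda$. "Degree" refers to cohomological degree unless otherwise stated. Omitted coefficients are $k$.

Differentiation of modules gives a natural map
$$r:H^*(N,M)\to H^*(L,M),$$
which preserves weights and cup products. We use the same letter for subgroups of $N$.

### 2.2. Comparison with $G$

In this subsection $k=\mathbb F_{p^n}$. The formula $t\Pi^i\mapsto\sum_{a\bmod n}t^{p^a}e_{a,a+i}$ defines an isomorphism of algebras
$$k\otimes_{\mathbb F_p}\mathfrak P/p\mathfrak P\ \cong\ J.\tag{2.1}$$
Under it, the image of $\mathfrak P^i$ spans the paths of length at least $i$. We obtain a homomorphism $\iota:G\to N(k)$ with
$$\iota^*x_{a,b}=t_{b-a}^{\,p^a},$$
and hence a ring map $\iota^*:H^*(N)\to H^*(G,k)$. This map is obtained by extension of scalars from $H^*(N,\mathbb F_p)\to H^*S(n)$.

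**Proposition 2.1.**

(a) *If $r:H^*(N)\to H^*(L)$ is onto in degrees $s-1$ and $s$, then $\dim H^s(G,k)=\dim H^s(L)$.*

(b) *Let $R\subset H^*(N)$ be a subspace graded by degree and weight. If $r:R\to H^*(L)$ is bijective, so is $\iota^*:R\to H^*(G,k)$.*

(c) *Suppose a weight-homogeneous class $w\in H^s(N)$ satisfies $r(w)\ne0$ and $\iota^*w=0$. Then $\dim H^i(G,k)<\dim H^i(L)$ for $i=s-1$ and $i=s$.*

*Proof.* Let $v$ be the order function of the $\mathfrak P$-adic filtration, so $v(p)=n$. Since $p-1>n$, the function $g\mapsto v(g-1)/n$ is a $p$-valuation on $G$. The associated graded Lie algebra is $\bigoplus_{i\ge1}\mathfrak P^i/\mathfrak P^{i+1}$, on which the $p$-th power map induces multiplication by $p$. Its quotient by the image of this operator becomes $L$ after tensoring with $k$.

Choose $g_1,\dots,g_{n^2}\in G$, with $\ell_i=v(g_i-1)\le n$, whose symbols $\xi_i$ form a basis of this quotient. We use Lazard's theorem, reduced modulo $p$ ([La, III.2.3.3]; see also [So] and [KP, §2.1]):

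* The ordered monomials $\prod(g_i-1)^{m_i}$ form a topological basis of $k[[G]]$.
* The closed spans $\mathrm{Fil}^\ell$ of those with $\sum m_i\ell_i\ge\ell$ form a ring filtration.
* Sending $\xi_i$ to the symbol of $g_i-1$ gives an isomorphism $\mathcal U(L)\cong\operatorname{gr}k[[G]]$, where $\mathcal U$ denotes the enveloping algebra.

Filter the coalgebra $C(G,k)$ of continuous functions by $F_\ell=(k[[G]]/\mathrm{Fil}^{\ell+1})^*$. Its associated graded is the graded dual $\mathcal U(L)^\vee$. The induced filtration of the continuous cochain complex is exhaustive and bounded below, and its associated graded is the cobar complex of $\mathcal U(L)^\vee$. We get a convergent spectral sequence
$$E_1=H^*(L)\Longrightarrow H^*(G,k).\tag{2.2}$$

We next identify the associated graded of $\iota^*$. Let $\mathcal D=k[N]^*$, a complete algebra graded by length. The transpose of $\iota^*$ is a continuous algebra map $\iota_*:k[[G]]\to\mathcal D$. The coordinates of $\iota(g_i)$ of length less than $\ell_i$ vanish. Therefore
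$$\iota_*(g_i-1)=\xi_i+(\text{terms of length}>\ell_i),$$
where $\xi_i$ is viewed as a tangent vector at $1$. So $\iota_*$ is filtered, and its associated graded is the natural map $\mathcal U(L)\to\mathcal D$. Dually, $\iota^*$ is filtered, and its associated graded is the map $k[N]\to\mathcal U(L)^\vee$ that induces $r$.

Hence, if $w\in H^*(N)$ is homogeneous of length $\ell$, then $r(w)$ is a permanent cycle in (2.2). Its class in $E_\infty$ is the image of $\iota^*w$ in $\operatorname{gr}_\ell H^*(G,k)$.

In (a), no differential enters or leaves degree $s$. In (b), the spectral sequence collapses and $\iota^*|_R$ is an isomorphism on associated graded spaces. In (c), a nonzero permanent cycle vanishes in $E_\infty$, so some differential from degree $s-1$ to degree $s$ is nonzero. ∎

Theorem A is stated without reference to a spectral sequence, so we need not identify (2.2) with Ravenel's.

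## 3. A weight lemma

For $1\le a\le n$, write $J=\mathfrak u\oplus\mathfrak a$, where $\mathfrak u$ is spanned by the $e_{a,b}$ with $b\le n$ and $\mathfrak a$ by those with $b>n$. Then $U=1+\mathfrak u$ is the upper unitriangular subgroup of $\mathrm{GL}_n$.

Let $K$ be $N$ or $U$, with Lie algebra $\mathfrak k$. Let $Q_K^+$ be the monoid generated by the weights of $\mathfrak k^*$.

**Lemma 3.1.** *Let $M$ be a finite-dimensional graded $K$-module, and let $\Sigma$ be the set of weights of $\Lambda\mathfrak k^*\otimes M$.*

(i) *Every weight of $H^*(K,M)$ lies in $\Sigma+pQ_K^+$.*

(ii) *If $\lambda\notin\Sigma+p(Q_K^+\smallsetminus0)$, then $r:H^*(K,M)_\lambda\to H^*(\mathfrak k,M)_\lambda$ is bijective.*

*Proof.* Let $\Omega^\bullet$ be the algebraic de Rham complex of $K$, with $K$ acting by translation. Invariant forms give $\Omega^j\cong k[K]\otimes\Lambda^j\mathfrak k^*$. Thus each $M\otimes\Omega^j$ is injective, and $(M\otimes\Omega^\bullet)^K$ is the Chevalley–Eilenberg complex of $M$. Hence
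$$\mathbb H^*(K,M\otimes\Omega^\bullet)=H^*(\mathfrak k,M).$$
The inclusion of constants $k\to\Omega^\bullet$ induces $r$. Indeed, Taylor expansion at $1$ maps $\Omega^\bullet$ to the standard injective resolution $\operatorname{Hom}_k(\mathcal U(\mathfrak k)\otimes\Lambda^\bullet\mathfrak k,k)$ of the trivial $\mathfrak k$-module. This map is compatible with constants and induces the identity of the Chevalley–Eilenberg complex.

As a variety, $K$ is an affine space with homogeneous coordinates. The cohomology of $k[x]\to k[x]\,dx$ has basis $x^{pi}$ for $i\ge0$ and $x^{pi-1}dx$ for $i\ge1$. By the Künneth formula, the cohomology modules of $\Omega^\bullet/k$ have all their weights in $p(Q_K^+\smallsetminus0)$. Filtering by length shows that each is a union of finite iterated extensions of one-dimensional modules with trivial $K$-action.

Let $\Sigma'$ be the set of weights of $H^*(K,M)$. By dévissage, the weights of $\mathbb H^*(K,M\otimes(\Omega^\bullet/k))$ lie in $\Sigma'+p(Q_K^+\smallsetminus0)$. The long exact sequence gives:
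$$r\text{ is bijective in every weight outside }\Sigma'+p(Q_K^+\smallsetminus0).\tag{3.1}$$

Lengths are bounded below on $\Sigma'$. Given $\lambda\in\Sigma'$, choose $\mu\in\Sigma'\cap(\lambda-pQ_K^+)$ of least length. By (3.1), $H^*(\mathfrak k,M)_\mu\ne0$, so $\mu\in\Sigma$. This proves (i). Part (ii) follows from (i) and (3.1). ∎

**Corollary 3.2.** *If all weights of $M$ lie in $Q^+$ and all coefficients of $\lambda$ are less than $p$, then $r:H^*(N,M)_\lambda\to H^*(L,M)_\lambda$ is bijective.*

*Proof.* Here $\Sigma\subset Q^+$, so every element of $\Sigma+p(Q^+\smallsetminus0)$ has a coefficient at least $p$. ∎

*Proof of Theorem A(4).* The weights of $\Lambda^sL^*$ have all coefficients at most $s$. So $r$ is onto in degrees less than $p$, and Proposition 2.1(a) applies. ∎

## 4. A nonzero differential when $p\le 2n-3$

Assume $n+2\le p\le2n-3$, and take $k=\mathbb F_{p^n}$. Put $m=p-n$, so that
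$$2\le m\le n-3.$$
We construct classes $\beta,q\in H^2(N)$ and $y\in H^{p-1}(N)$, homogeneous in weight, such that
$$\iota^*\beta=\iota^*q,\qquad\beta y=0,\qquad r(qy)\ne0.\tag{4.1}$$
Then $\iota^*(qy)=\iota^*(\beta y)=0$. Proposition 2.1(c), applied to $w=qy\in H^{p+1}(N)$, proves Theorem A(1).

### 4.1. The classes $\beta$ and $q$

Let $\Phi(u,u')=\big((u+u')^p-u^p-u'^p\big)/p\in\mathbb Z[u,u']$. The coordinate $t=x_{0,1}$ is a homomorphism $N\to\mathbb G_a$. Define
$$\beta(g,g')=\Phi(t(g),t(g')),\qquad q(g,g')=\sum_{c=2}^{n+1}x_{1,c}(g)\,x_{c,n+2}(g').$$
The first is the pullback of the Witt cocycle. The second is the coefficient of $e_{1,n+2}$ in $gg'$, computed in the algebra that also allows paths of length $n+1$. Associativity in that algebra shows that $q$ is a cocycle. Antisymmetrizing gives
$$r(q)=\pm\sum_{c=2}^{n+1}h_{1,c}h_{c,n+2}.\tag{4.2}$$

**Lemma 4.1.** *We have $\iota^*\beta=\iota^*q$ in $H^2(G,k)$.*

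*Proof.* Put $t_0=1$. Then
$$gg'=1+\sum_{i\ge1}\sum_{j=0}^i\big[t_j(g)\,t_{i-j}(g')^{p^j}\big]\Pi^i.$$
Teichmüller lifts satisfy $[u]+[u']\equiv[u+u']-p[\Phi(u,u')^{1/p}]\pmod{p^2}$. Modulo $\Pi^{n+2}$, the only carry comes from the coefficient of $\Pi$. Hence
$$t_{n+1}(gg')=\sum_{j=0}^{n+1}t_j(g)\,t_{n+1-j}(g')^{p^j}-\Phi(t_1(g),t_1(g'))^{1/p}.$$
Raising to the $p$-th power gives
$$t_{n+1}^p(gg')-t_{n+1}^p(g)-t_{n+1}^p(g')=(\iota^*q)(g,g')-(\iota^*\beta)(g,g').$$
The left side is a coboundary. ∎

### 4.2. Classes killed by $\beta$

Let $P_j\subset k[z]$ be the polynomials of degree at most $j$ in $z$, with the action $(gf)(z)=f(z+t(g))$. It is a graded $N$-module if $z$ has weight $\alpha_0$. Multiplication $P_i\otimes P_j\to P_{i+j}$ is equivariant. So is the map $\tau:P_{p-1}\to k$ taking the coefficient of $z^{p-1}$.

**Lemma 4.2.** *For every $Y\in H^*(N,P_{p-1})$ we have $\beta\cdot\tau_*Y=0$.*

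*Proof.* The identity
$$\Phi(z+u,u')-\Phi(z,u+u')+\Phi(z,u)=\Phi(u,u')$$
shows that the cochain $g\mapsto\Phi(z,t(g))\in P_{p-1}$ has coboundary $\beta\cdot1$. So $\beta\cdot1=0$ in $H^2(N,P_{p-1})$.

For integer polynomials $f_1,f_2$ of degree less than $p$, put
$$\langle f_1,f_2\rangle=\sum_{i=0}^{p-1}(-1)^if_1^{(i)}(z)\,f_2^{(p-1-i)}(z).$$
Its derivative telescopes to zero, so it is constant in $z$. It therefore defines a translation-invariant pairing, which reduces to an $N$-invariant pairing on $P_{p-1}$. Moreover $\langle1,f\rangle=(p-1)!\,\tau(f)=-\tau(f)$. Taking cup products along this pairing gives $\beta\cdot\tau_*Y=-\langle\beta\cdot1,Y\rangle=0$. ∎

### 4.3. The class $y$

The Chevalley–Eilenberg complex $\Lambda L^*\otimes k[z]$ is a differential graded algebra with $dz=h_{0,1}=h_{n,n+1}$. Define
$$\eta_b=h_{0,b}+z\,h_{1,b}\quad(2\le b\le m+1),\qquad\zeta_a=h_{a,n+1}-z\,h_{a,n}\quad(1\le a\le n-1).$$
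In their differentials the terms containing $h_{0,1}$ cancel, leaving
$$d\eta_b=-\sum_{c=2}^{b-1}\eta_c\,h_{c,b},\qquad d\zeta_a=-\sum_{c=a+1}^{n-1}h_{a,c}\,\zeta_c.$$
Since $\eta_c^2=\zeta_c^2=0$, the products
$$\eta=\eta_2\cdots\eta_{m+1}\in\Lambda^mL^*\otimes P_m,\qquad\zeta=\zeta_1\cdots\zeta_{n-1}\in\Lambda^{n-1}L^*\otimes P_{n-1}$$
are cocycles.

Each $\eta_b$ and each $\zeta_a$ is homogeneous, with a weight whose coefficients are $0$ or $1$. So the weights of $\eta$ and of $\zeta$ have all coefficients at most $n-1<p$. By Corollary 3.2, their classes lift to homogeneous classes
$$\tilde\eta\in H^m(N,P_m),\qquad\tilde\zeta\in H^{n-1}(N,P_{n-1}).$$
As $m+n-1=p-1$, we may define $y=\tau_*(\tilde\eta\tilde\zeta)\in H^{p-1}(N)$. Lemma 4.2 gives $\beta y=0$. Taking the coefficient of $z^{p-1}$ in $\eta\zeta$ gives
$$r(y)=\pm\prod_{b=2}^{m+1}h_{1,b}\ \prod_{a=1}^{n-1}h_{a,n}.\tag{4.3}$$

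### 4.4. Nonvanishing of $r(qy)$

Let $\mathfrak s\subset L$ be spanned by
$$e_{a,n}\ \ (1\le a\le n-1),\qquad e_{1,b}\ \ (2\le b\le m+2),\qquad e_{m+2,n+2}.$$
Since $m+2\le n-1$, these are $p+1$ distinct basis vectors. The composable pairs among them are the following.

* We have $e_{1,b}e_{b,n}=e_{1,n}$.
* We have $e_{1,m+2}\,e_{m+2,n+2}=0$, since the total length is $n+1$.
* We have $e_{m+2,n+2}\,e_{2,n}=0$, since the total length is $2n-m-2\ge n+1$.

So $\mathfrak s$ is a nilpotent Lie subalgebra.

On $\mathfrak s$, the form $h_{c,n+2}$ with $2\le c\le n+1$ is nonzero only for $c=m+2$ and $c=n+1$. Also $h_{1,n+1}$ vanishes on $\mathfrak s$. Hence (4.2) restricts to $\pm h_{1,m+2}h_{m+2,n+2}$.

By (4.3), $r(qy)$ therefore restricts, up to sign, to the product of all $p+1$ dual basis vectors of $\mathfrak s$. A nonzero top form on a nilpotent Lie algebra is not a coboundary: the differential into the top degree is given by the traces of the adjoint operators, which vanish. Thus $r(qy)\ne0$. This proves (4.1) and Theorem A(1). ∎

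For $(n,p)=(5,7)$, the nonzero class of $H^8(L)$ that dies in (2.2) is
$$h_{1,2}\,h_{1,3}\,h_{1,4}\,h_{1,5}\,h_{2,5}\,h_{3,5}\,h_{4,5}\,h_{4,7}.$$

## 5. Collapse when $p\ge2n-1$

In this section and the next, $p\ge2n-1$ and $k$ is any field of characteristic $p$.

### 5.1. Weight bounds

Call the coefficient of $\alpha_n$ in a weight its *winding number*. Put $V=\mathfrak a^*$. The weights of $\mathfrak u^*$ have winding number $0$, and those of $V$ have winding number $1$. Hence $\mathfrak a$ is an ideal with $\mathfrak a^2=0$, and
$$N=U\ltimes A,\qquad A=1+\mathfrak a.$$
Here $A$ is a vector group, and $N$ acts on $\mathfrak a$ by conjugation through $U$. Note that
$$2\dim\mathfrak a=n(n+1)<p^2.\tag{5.1}$$

Let $\epsilon_i$, for $i\in\mathbb Z/n$, be the standard basis of $\mathbb Z^n$. Define $\pi:Q\to\mathbb Z^n$ by $\pi(\alpha_i)=\epsilon_i-\epsilon_{i+1}$. Let $\|\lambda\|$ be the largest absolute value of a coordinate of $\pi(\lambda)$. We use three facts.

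**(W1)** *Every weight $\lambda$ of $\Lambda L^*$ has $\|\lambda\|\le n-1$.* Indeed, $\pi$ sends the weight of $h_{a,b}$ to $\epsilon_a-\epsilon_b$, and each ordered pair of residues occurs exactly once.

**(W2)** *If $0\ne\nu\in Q_U^+$, then $\|p\nu\|\ge p$.* Indeed, $\ker\pi$ is generated by $\sum_i\alpha_i$, while $\nu$ has winding number $0$.

**(W3)** *Call $\epsilon_i-\epsilon_j$ a positive root if $1\le i<j\le n$. Then $\pi$ sends all weights of $\mathfrak u^*$ to positive roots. It sends the weights of exactly $n$ basis vectors of $\mathfrak a$ to zero, and those of the others to positive roots.* Indeed, $\mathfrak a$ has basis $e_{a,b+n}$ with $1\le b\le a\le n$, and the weight of this vector maps to $\epsilon_b-\epsilon_a$.

### 5.2. Separation of weights

**Lemma 5.1.** *Let $M=\Lambda^p\mathfrak a$. If $p>3n-3$, we also allow $M=\Lambda^i\mathfrak a\otimes\Lambda^{p-i}\mathfrak a$. Then restriction to the Lie algebra $\mathfrak a$ gives an isomorphism*
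$$H^p(N,M)_0\ \xrightarrow{\ \sim\ }\ (\Lambda^pV\otimes M)_0^U.$$

*Proof.* Consider the weight zero part of the Lyndon–Hochschild–Serre spectral sequence [Ja, I.6.6]:
$$E_2^{s,j}=H^s\big(U,H^j(A)\otimes M\big)_0\Longrightarrow H^{s+j}(N,M)_0.$$
Since $p$ is odd, [Ja, I.4.27] gives
$$H^*(A)\cong\Lambda\Big(\bigoplus_{i\ge0}V^{(i)}\Big)\otimes\operatorname{Sym}\Big(\bigoplus_{i\ge1}V^{(i)}\Big).$$
The exterior generators have degree $1$ and the polynomial generators degree $2$. The weights of the Frobenius twist $V^{(i)}$ are $p^i$ times those of $V$.

The module $M$ has winding number $-p$, and $k[U]$ has winding number $0$. So only the part of $H^*(A)$ with winding number $p$ contributes. It consists of $\Lambda^pV$ in degree $p$ and one copy of $V^{(1)}$ in each of degrees $1$ and $2$.

Suppose $E_2^{s,j}\ne0$ for $j=1$ or $2$. By Lemma 3.1(i), there are weights $\kappa$ of $\Lambda\mathfrak u^*$ and $\mu$ of $M$ with $\kappa+\mu\in pQ$. By (W1), $\|\kappa+\mu\|$ is at most $2n-2$ for the first choice of $M$, and at most $3n-3$ for the others. In each case it is less than $p$. Hence $\pi(\kappa+\mu)=0$.

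By (W3), this forces $\mu$ to be a sum of $p$ weights of $\mathfrak a$ all killed by $\pi$. A basis monomial of $M$ has at most $n$ such factors for the first choice, and at most $2n$ for the others. But $p>n$. In the other cases, adding $p>3n-3$ and $p>n+1$ gives $p\ge2n$, and so $p>2n$ because $p$ is odd. This is a contradiction.

Only the row $j=p$ remains, so the edge map is an isomorphism onto $(\Lambda^pV\otimes M)^U_0$. Finally, $r:H^*(A)\to H^*(\mathfrak a)=\Lambda V$ is the identity on the subalgebra $\Lambda V$. ∎

### 5.3. A universal class

Let $\mathcal E=\Lambda\mathfrak a$, with $\Lambda^j\mathfrak a$ placed in cohomological degree $-j$ and zero differential. We use the Koszul sign rule throughout. Then $\mathcal E$ is a commutative Hopf algebra in complexes of graded $N$-modules, with $\mathfrak a$ primitive. In particular,
$$\mathcal R=\mathbb H^0(N,\mathcal E)_0=\bigoplus_jH^j(N,\Lambda^j\mathfrak a)_0$$
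is a commutative ring. Restriction to $\mathfrak a$ gives a ring map $\rho:\mathcal R\to\Lambda V\otimes\mathcal E$.

Choose a homogeneous basis $a_i$ of $\mathfrak a$, with dual basis $a_i^*$. The elements $a_i^*\otimes a_i$ commute and have square zero. Let $\theta_j$ be their $j$-th elementary symmetric function. Up to sign, $\theta_j$ is the identity of $\Lambda^j\mathfrak a$, so it is $U$-invariant of weight zero. We have $\theta_i\theta_j=\binom{i+j}{i}\theta_{i+j}$.

Let $\mathcal P$ be the divided power algebra over $k$, with basis $s_j$ and product $s_is_j=\binom{i+j}{i}s_{i+j}$. It has the standard presentation
$$\mathcal P=k[s_1,s_p,s_{p^2},\dots]/(s_1^p,\ s_p^p,\ s_{p^2}^p,\dots).$$

**Lemma 5.2.** *There is a ring map $\varphi:\mathcal P\to\mathcal R$ with $\varphi(s_j)\in H^j(N,\Lambda^j\mathfrak a)_0$ and $\rho\varphi(s_j)=\theta_j$ for all $j$.*

*Proof.* The map $(1+a)u\mapsto a$, for $a\in\mathfrak a$ and $u\in U$, is a $1$-cocycle $N\to\mathfrak a$ of weight zero. With the appropriate sign, its class $\gamma_1$ satisfies $\rho(\gamma_1)=\theta_1$. By Lemma 5.1 there is a class $\gamma_p\in H^p(N,\Lambda^p\mathfrak a)_0$ with $\rho(\gamma_p)=\theta_p$.

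Since $\theta_1^p=0$, injectivity in Lemma 5.1 gives $\gamma_1^p=0$. Also $\gamma_p^p=0$, because $\Lambda^{p^2}\mathfrak a=0$ by (5.1). So we may define $\varphi$ by
$$s_1\mapsto\gamma_1,\qquad s_p\mapsto\gamma_p,\qquad s_{p^i}\mapsto0\quad(i\ge2).$$
The ring maps $\rho\varphi$ and $s_j\mapsto\theta_j$ agree on generators, hence everywhere. ∎

Put $\gamma=\sum_j\varphi(s_j)$ and $\Theta=\sum_j\theta_j$. Both sums are finite.

Consider the Chevalley–Eilenberg complex
$$\Lambda L^*\otimes\mathcal E=\Lambda\mathfrak u^*\otimes\Lambda V\otimes\mathcal E.$$
A monomial of weight zero has equally many factors from $V$ and from $\mathfrak a$. Its total degree is therefore its number of factors from $\mathfrak u^*$. So the cochains of weight zero and total degree zero lie in $\Lambda V\otimes\mathcal E$, and they are determined by their restriction to $\mathfrak a$. It follows that $\Theta$ is a cocycle for $L$ and represents $r(\gamma)$.

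### 5.4. Lifting all classes

Inflation, cup product with $\gamma$, and the evaluation pairing $\mathcal E^*\otimes\mathcal E\to k$ define a map
$$\Psi:\mathbb H^*(U,\mathcal E^*)\to H^*(N),\qquad\Psi(w)=\langle\operatorname{inf}w,\gamma\rangle.$$
It preserves degree and weight. The same construction with $\Theta$ defines $\psi:\mathbb H^*(\mathfrak u,\mathcal E^*)\to H^*(L)$, and
$$r\Psi=\psi r.$$
On cochains, $\psi$ is the map $\Lambda\mathfrak u^*\otimes\mathcal E^*\to\Lambda\mathfrak u^*\otimes\Lambda V$ given by contraction with $\Theta$. It is a chain map because $\Theta$ is a cocycle. It is bijective because each $\theta_j$ is, up to sign, the identity of $\Lambda^j\mathfrak a$. Thus $\psi$ is an isomorphism, and $\Lambda\mathfrak u^*\otimes\mathcal E^*$ has the same weights as $\Lambda L^*$.

Define
$$R_0=\bigoplus_{\|\lambda\|\le n-1}\mathbb H^*(U,\mathcal E^*)_\lambda.$$
Suppose $\|\lambda\|\le n-1$ and $\lambda=\mu+p\nu$, where $\mu$ is a weight of $\Lambda L^*$ and $0\ne\nu\in Q_U^+$. Then (W1) and (W2) give
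$$p\le\|\lambda-\mu\|\le2n-2,$$
contrary to assumption. So Lemma 3.1(ii), applied to each exterior power in $\mathcal E^*$, shows that $r$ is bijective in every weight $\lambda$ with $\|\lambda\|\le n-1$. By (W1), these include all weights of $\mathbb H^*(\mathfrak u,\mathcal E^*)$.

Hence $r\Psi:R_0\to H^*(L)$ is bijective. The graded subspace
$$R=\Psi(R_0)\subset H^*(N)$$
therefore maps isomorphically onto $H^*(L)$. Proposition 2.1(b) proves Theorem A(2). ∎

## 6. The ring structure

Assume $p>3n-3$. As noted in Lemma 5.1, this implies $p>2n$, so §5 applies. We show that $R$ is a subring of $H^*(N)$. Give $\mathcal E^*$ the product dual to the coproduct $\Delta$ of $\mathcal E$.

**The subspace $R_0$ is a subring.** Suppose classes in $R_0$ of weights $\lambda$ and $\lambda'$ have nonzero product. By Lemma 3.1(i), $\lambda+\lambda'=\mu+p\nu$ with $\|\mu\|\le n-1$ and $\nu\in Q_U^+$. Then $\|p\nu\|\le3n-3<p$, so $\nu=0$ by (W2). The product thus lies in $R_0$.

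**The map $\Psi$ is multiplicative.** Let $\mathcal R_2=\mathbb H^0(N,\mathcal E\otimes\mathcal E)_0$, again a commutative ring. For $x\in\mathcal R$, write $x',x''\in\mathcal R_2$ for its images under the two inclusions of $\mathcal E$. Consider the maps $\mathcal P\to\mathcal R_2$ given by
$$s_j\mapsto\Delta_*\varphi(s_j)\qquad\text{and}\qquad s_j\mapsto\sum_{i=0}^j\varphi(s_i)'\,\varphi(s_{j-i})''.$$
Both are ring maps, the second because $s_j\mapsto\sum s_i\otimes s_{j-i}$ is the coproduct of $\mathcal P$. We compare them on generators.

* They agree on $s_1$, since $\mathfrak a$ is primitive.
* Their values on $s_p$ have the same restriction to $\mathfrak a$, since $(1\otimes\Delta)\theta_p=\sum_i\theta_i'\theta_{p-i}''$. By Lemma 5.1, applied to each $\Lambda^i\mathfrak a\otimes\Lambda^{p-i}\mathfrak a$, the values are equal.
* They both vanish on $s_{p^i}$ for $i\ge2$, by (5.1).

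The two maps are therefore equal. Summing over $j$ gives $\Delta_*\gamma=\gamma'\gamma''$.

View $\gamma$ as a morphism $\mathcal E^*\to k$ in the derived category of graded $N$-modules. The identity $\Delta_*\gamma=\gamma'\gamma''$ says that this morphism respects products. Since $\Psi$ is inflation followed by composition with it, $\Psi$ is a ring map.

*Proof of Theorem A(3).* Take $k=\mathbb F_p$. Then $R$ is a subring of $H^*(N,\mathbb F_p)$, and $r:R\to H^*(L(n,n),\mathbb F_p)$ is a ring isomorphism. The ring map $\iota^*:R\to H^*S(n)$ becomes bijective over $\mathbb F_{p^n}$ by Proposition 2.1(b). Hence it is bijective. ∎

I do not claim that the bound in A(3) is sharp.

## 7. Consequences

*Proof of Corollary B.* The first assertion is A(1) and A(2). For the second, we must decide when $[n+2,2n-3]$ contains a prime. It contains none for $n\le4$ or $n=6$, and it contains $7$ for $n=5$.

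Ramanujan [Ra] proved that $(x/2,x]$ contains at least two primes when $x\ge11$. So for $n\ge7$ there are two primes in $[n,2n-2]$. At most one of $n$ and $n+1$ is prime, and $2n-2$ is not prime. Hence one of the two lies in $[n+2,2n-3]$. ∎

*Proof of Corollary C.* Take $n=p-2$ and $\Gamma=G$. For $p\ge7$ we have $n+1<p\le2n-3$. Since $1/n>1/(p-1)$, the logarithm and exponential are inverse bijections between $G$ and $\mathfrak P$. The group $G$ is saturated, with Lie lattice $\mathfrak P$.

By (2.1), $H^*(\mathfrak P,\mathbb F_p)\otimes\mathbb F_{p^n}\cong H^*(L)$. So A(1) gives the inequality. The integral statement follows because, on both sides, the universal coefficient sequence determines the mod $p$ dimensions from the integral cohomology modules. ∎

The method also applies to pro-$p$ Iwahori subgroups. Kongsgaard [Ko] computed their cohomology in small rank, and [DL] computes the torus-invariant part.

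**Theorem D.** *Let $F/\mathbb Q_p$ be unramified of degree $f$, with residue field $k$. Let $I$ be a pro-$p$ Iwahori subgroup of $\mathrm{GL}_n(F)$, and let $p>n+1$.*

1. *If $p\ge2n-1$, then $H^*(I,k)\cong H^*(L)^{\otimes f}$ as graded vector spaces. If $p>3n-3$, they are isomorphic as graded algebras.*
2. *If $p\le2n-3$ and $f\ge2$, then $\dim H^p(I,k)<\dim H^p(L^{\oplus f})$.*

*Proof.* Write $I=1+\mathfrak Q$, where $\mathfrak Q\subset M_n(\mathcal O_F)$ consists of the matrices that are strictly upper triangular modulo $p$. Send the matrix unit $E_{ab}$ to $e_{a,b}$ for $a<b$, and send $pE_{ab}$ to $e_{a,b+n}$ for $a\ge b$. This identifies $\mathfrak Q/p\mathfrak Q$ with $J$, and the $\mathfrak Q$-adic filtration with the length filtration. Also $\mathfrak Q^{i+n}=p\mathfrak Q^i$.

Thus $k\otimes_{\mathbb F_p}\mathfrak Q/p\mathfrak Q\cong J^f$. We get $\iota:I\to N(k)^f$, whose components are successive Frobenius twists of the first. The proof of Proposition 2.1 uses only these properties, so it applies to $I$, $N^f$ and $L^{\oplus f}$. Part (1) follows from the Künneth formula, using the subspace $R^{\otimes f}$.

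For (2), write the $(1,2)$ entry of $g\in I$ as $[x_{1,2}(g)]+p[u(g)]$ modulo $p^2$. Matrix multiplication and the Witt addition formula give
$$u(gg')^p-u(g)^p-u(g')^p=q(g,g')^p-\Phi\big(x_{1,2}(g),x_{1,2}(g')\big).$$
Let $\beta_1$ and $y_1$ be obtained from $\beta$ and $y$ by the automorphism of $k[N]$ that shifts all indices by $1$. Then $\beta_1y_1=0$. The displayed formula says that $\beta_1$ on the first factor of $N^f$ and $q$ on the second factor have the same pullback to $I$.

Hence $w=y_1\otimes q\otimes1\otimes\dots\otimes1$ satisfies $\iota^*w=0$. By §4.4, both $r(y_1)$ and $r(q)$ are nonzero, so $r(w)\ne0$. Proposition 2.1(c) applies. ∎

Theorem D leaves open the Iwahori case with $F=\mathbb Q_p$ and $n+1<p\le2n-3$.
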